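\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\numberwithin{equation}{section}

\def\P{\mathbb P}
\def\E{\mathbb E}
\def\Z{\mathbb Z}
\def\eps{\varepsilon}
\def\one{\mathbf 1}
\DeclareMathOperator{\var}{Var}

\title{Localization of the Lorentz mirror walk in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Put a two-sided diagonal mirror at each vertex of $\Z^2$ independently with probability $p$, choose its orientation uniformly, and follow a ray of light along the edges. We prove that for every $p>0$, almost surely every trajectory is closed. This settles the localization conjecture for the planar Lorentz mirror model. The proof is a Mermin--Wagner type argument for the number of rays crossing a strip, based on a switching lemma for pairs of rays.
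\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main result}

\subsection{Deterministic transport in the plane}

A particle moving deterministically through a frozen random medium looks like a random walk until it meets its own past. In high dimensions such meetings are rare, and one can hope to control them. Elboim, Gloria and Hern\'andez \cite{EGH} did so for the Lorentz mirror walk: in dimensions $d\ge4$ it is diffusive at all times polynomial in the inverse of a small mirror density.

In the plane the particle meets its past on every scale. A long-standing conjecture asserts that one of these meetings eventually closes the trajectory, whatever the density of mirrors; see \cite[Section 13.3]{G} and \cite{EGH}. The mirror model, which goes back to Ruijgrok and Cohen \cite{RC}, has no evident monotonicity, and the conjecture is expected to hold only marginally. Field theory \cite{JRS,NSSO} predicts that the number of rays crossing a box of size $r$ grows like $\log r$, and that a given ray reaches distance $r$ with probability of order $1/\log r$. In this paper we prove the conjecture at every density.

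\subsection{Localization of the Lorentz mirror walk}

Let $p\in(0,1]$. The \emph{state} $\omega_v$ of a vertex $v\in\Z^2$ is one of the three pairings of the four edges at $v$. The states are independent. Each of the two mirrors has probability $p/2$, and the pairing of opposite edges has probability $1-p$. Following the pairings partitions the edges into \emph{trajectories}, each of which is a finite \emph{loop} or is infinite in both directions. Density $p$ in the convention of \cite{EGH} corresponds to $2p/3$ here.

\begin{thm}\label{th:main}
For every $p\in(0,1]$, almost surely all trajectories of the Lorentz mirror model on $\Z^2$ are finite.
\end{thm}

For $p=1$ the trajectories are interfaces of critical bond percolation and the theorem is classical \cite{BT,G}. We therefore assume $p<1$ from now on. Our proof is by contradiction and gives no rate of decay for the probability of reaching distance $r$.

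The case $p<1$ is described as open in the recent papers \cite{R,Z}. Quas \cite{Q} proved that the two halves of an infinite trajectory would have to meet infinitely often. Zerner \cite{Z} constructed stationary planar graphs with infinite trajectories of exactly this kind, so that property alone cannot suffice. Kozma and Sidoravicius \cite{KS} showed that distance $r$ is reached with probability at least $1/(2r+1)$. Hence the loops in Theorem~\ref{th:main} have infinite expected diameter. Li \cite{L} proved polynomial localization on cylinders, and Ryan \cite{R} proved decay of connection probabilities, in a range of parameters, when each loop is given weight $2$.

Several of our tools have antecedents. The switching lemma uses the last-exit bijection behind the BEST theorem \cite{AB}, and loop erasure enters it as it does in Fomin's identity \cite{F}. The concentration estimate is an adaptive analogue of bounds for read-$k$ families \cite{GLSS}; a related negative correlation inequality appears in Klippel's work on the interchange process \cite{K}. The idea of exploring one configuration in several orders is borrowed from percolation \cite{AKN,GZ}.

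\subsection{Ideas in the proof}

Let $N_j$ be the mean number of rays that cross a strip of width $2^j$, per length $2^j$.

Suppose first that $N_j\to\infty$. Then the origin can be connected to any of about $N_j$ rays at scale $2^j$, so its trajectory closes at that scale with conditional probability at least of order $1/N_j$. We must show that $\sum_j1/N_j=\infty$. Since $N_j$ should be of order $j$, there is little room for error.

We measure transport by placing sparse \emph{pins} on the trajectories and summing the squared distances between consecutive pins. Inserting a pin changes this energy by $2Y_1\cdot Y_2$, where $Y_1,Y_2$ are the displacements to the neighboring pins. We show that $(Y_1,Y_2)$ is almost a uniformly chosen pair among $n\gtrsim N_j/\log N_j$ displacements. The correlation of such a pair is at least $-1/(n-1)$. Consequently the energy can grow only very slowly as the pins are thinned out, and this is just enough.

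If $N_j$ does not tend to infinity, we show that there is at most one infinite trajectory. The order in which it visits four distant edges is random, and a martingale argument shows that rearranging only two of its arcs can change this order. A rearrangement either closes a large loop or reverses part of the trajectory. In the second case the nonplanarity of $K_{3,3}$ forces two arcs to cross, and switching them closes a large loop after all. Large loops through a given edge are unlikely, which is a contradiction.

\subsection{Organization of the paper}

Section~\ref{sec:tools} introduces switching and concentration. Section~\ref{sec:structure} reduces the theorem to three propositions, which the remaining sections prove. The constants $c,C>0$ may depend on $p$ and on parameters that have been fixed, but never on the scale.

\section{Strands and switching}\label{sec:tools}

\subsection{Strands and crossing numbers}

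A \emph{segment} is a finite portion of a trajectory between midpoints of edges, which are its \emph{terminals}. Segments are \emph{disjoint} if they share no half-edge; they may share vertices.

A \emph{boundary edge} of $D\subset\Z^2$ has exactly one endpoint in $D$. The ray entering $D$ through a boundary edge, stopped when it leaves $D$, is a \emph{strand} of $D$. Distinct strands are disjoint. Strands of a finite set are finite. So are, almost surely, the strands of a strip, because a ray cannot pass a transversal row of alternating mirrors.

Put $\Lambda_r=[-r,r]^2\cap\Z^2$ and $A(r,R)=\Lambda_R\setminus\Lambda_r$. A \emph{crossing} of a strip or an annulus is a strand joining its two boundary components. Let $n(r,R)$ be the number of crossings of $A(r,R)$. A ray that goes from $\Lambda_r$ to the outside of $\Lambda_R$ has a \emph{first crossing} of $A(r,R)$.

Let $t(w)$ be the probability that the strand of $\{0<x<w\}$ starting at a given boundary edge is a crossing. Define
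\[
N_j:=2^j\,t(2^j),\qquad j\ge1.
\]
Clearly $N_j\le2^j$ and $N_{j+1}\le2N_j$.

\subsection{The switching lemma}

Let $\alpha$ from $a$ to $b$ and $\beta$ from $c$ to $d$ be disjoint segments with four distinct terminals. They are \emph{linked} if every path from $a$ to $b$ along edges of $\alpha$ has a vertex in common with $\beta$, or if the same holds with their roles exchanged. For example, two strands of a rectangle or a strip with alternating terminals are linked.

A \emph{rearrangement} of $H=\alpha\cup\beta$ is a configuration that differs from $\omega$ only at vertices visited twice by $H$, and in which $H$ is again the union of two segments. Its \emph{weight} is the product of the probabilities of the states at these vertices. A rearrangement does not affect any segment disjoint from $H$. Set $\kappa=\frac12\min(p/2,1-p)$.

\begin{lemma}[Switching]\label{lem:switch}
The total weight of the rearrangements of $H$ that join $a$ to $d$ is at least $\kappa$ times the total weight of those that join $a$ to $b$ and $c$ to $d$ by linked segments.
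\end{lemma}

\begin{proof}
By symmetry it suffices to treat the first alternative in the definition of linking, with the constant $2\kappa$. Orient the two segments away from $a$ and $c$. We prove the inequality for each resulting orientation of $H$ separately.

Every twice-visited vertex now has two admissible states. Write the probability $w$ of a state as $2\kappa+(w-2\kappa)$, and accordingly declare the vertex \emph{free} with probability $2\kappa/w\ge2\kappa$, independently. Fix the set of free vertices and the states of all other vertices. The remaining rearrangements have equal weight. Let $U$ of them join $a$ to $b$, and let $S$ of them join $a$ to $d$.

A \emph{forest} is a choice of one outgoing edge at each free vertex such that following the choices always leads to $b$ or $d$. Fix an order of $a$ and $c$, traverse the two segments in this order, and record the last exit from each free vertex. This gives a forest. Conversely, given a forest, run two walkers in that order, letting them take the non-forest edge at the first visit to a free vertex and the forest edge at the second. No edge is used twice, so they end at $b$ and $d$. If a free vertex were not visited twice, its forest edge would be unused, and so would all subsequent forest edges up to $b$ or $d$, which is impossible. Thus each order gives a bijection between the $U+S$ rearrangements and the forests.

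We count the forests in which $a$ leads to $d$ in two ways. If $c$ goes first, the forest path from $a$ ends where the segment from $a$ does, so the count is $S$.

If $a$ goes first, let $\pi$ be the path obtained from its segment by always taking that segment's own last exit from a free vertex. The forest path from $a$ follows $\pi$, unless $\pi$ meets the second segment at a free vertex, in which case it ends where the second segment does. Let $U'$ and $S'$ count the rearrangements of the two kinds having such a meeting. The count is $U'+(S-S')$. Hence $S\ge S'=U'$.

Finally, start from a linked pair. The path $\pi$ depends only on which self-intersections of $\alpha$ are free. It meets $\beta$ at some vertex, and that vertex is free with conditional probability at least $2\kappa$. Summing over the choices of free vertices proves the lemma.
\end{proof}

Reversing $\beta$ gives the same bound for joining $a$ to $c$. We use the lemma as follows. If $\Phi\ge0$ depends only on the states outside $D$ and on the strands of $D$ with terminals other than $a,b,c,d$, then
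\begin{equation}\label{eq:switch}
\kappa\,\E[\Phi;\ ab\text{ and }cd\text{ are linked strands of }D]\le\E[\Phi;\ ad\text{ and }cb\text{ are strands of }D].
\end{equation}
To \emph{switch} two strands means to apply \eqref{eq:switch} and sum over their terminals. The right-hand side then counts the ways of recovering these terminals from the new configuration.

\subsection{Preliminary estimates}

The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}[Concentration]\label{lem:conc}
Let $D$ be contained in a strip and let $e$ range over finitely many boundary edges of $D$. Let $F_e\in[-1,1]$ be a function of the strand starting at $e$, and put $Z=\sum_eF_e$ and $m=\sum_e\E|F_e|$. For every $q<\infty$,
\[
\|Z-\E Z\|_q\le C_q\sqrt{1+m}.
\]
\end{lemma}

When working at a scale $j$ we write $N=N_j$. An event is \emph{overwhelming} if its complement has probability at most $C_kN^{-k}$ for every $k$. By Lemma~\ref{lem:conc}, a count of strands whose mean is at least a positive power of $N$ is overwhelmingly within a factor $2$ of its mean.

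A segment of diameter at least $2^{i+2}$ contains a crossing of one of the strips of a grid of mesh $2^i$. Hence the maximal number $W$ of disjoint segments of this diameter in a box of side $\lambda2^i$ satisfies
\begin{equation}\label{eq:upper}
\|W\|_q\le C_{q,\lambda}(1+N_i).
\end{equation}

\section{The dichotomy and structure of the proof}\label{sec:structure}

Fix an edge $e_0$ at the origin, and let $\theta$ be the probability that its trajectory is infinite.

\begin{proposition}[Many crossings close the trajectory]\label{prop:close}
If $N_j\to\infty$ and $\theta>0$, then $\sum_j1/N_j<\infty$.
\end{proposition}

\begin{proposition}[Crossing numbers grow slowly]\label{prop:slow}
If $N_j\to\infty$, then $\sum_j1/N_j=\infty$.
\end{proposition}

\begin{proposition}[Bounded crossing numbers]\label{prop:bounded}
If $\liminf_jN_j<\infty$, then $\theta=0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:main}]
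If $N_j\to\infty$, Propositions~\ref{prop:close} and~\ref{prop:slow} give $\theta=0$. Otherwise Proposition~\ref{prop:bounded} does. All edges are equivalent under the symmetries of the model, and there are countably many of them.
\end{proof}

Section~\ref{sec:rsw} constructs many rays of any prescribed shape. Section~\ref{sec:exchange} uses them to exchange the endpoints of two rays and to prove Proposition~\ref{prop:close}. Proposition~\ref{prop:slow} is proved in Section~\ref{sec:pins}. Section~\ref{sec:bounded} proves Proposition~\ref{prop:bounded} using only Section~\ref{sec:tools}.

\section{The Russo--Seymour--Welsh argument}\label{sec:rsw}

Call $j$ \emph{regular} if $2^iN_i\le2^jN_j$ for all $i\le j$. In this section $j$ is regular, $r=2^j$, and $N=N_j$ is large; hence $r\ge N$ is large too. By \eqref{eq:upper}, for fixed $\delta,\lambda>0$,
\begin{equation}\label{eq:regular}
\big\|\text{maximal number of disjoint segments in }\Lambda_{\lambda r}\text{ of diameter}\ge\delta r\big\|_q\le CN.
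\end{equation}

\begin{proposition}\label{prop:rsw}
Let $\Gamma$ be a polygonal curve and $\eps>0$. There is $c>0$ with the following property. If $j$ is regular and $N\ge1/c$, then the expected maximal number of disjoint segments within uniform distance $\eps r$ of $r\Gamma$, up to parametrization, is at least $cN$.
\end{proposition}

\begin{proof}
Let $u=\eta r$, where $\eta\le2^{-10}$ is a small fixed power of $2$. A \emph{tube} is a translate or rotation of $\{|x|<u,\ 0\le y\le14u\}$.

\medskip\noindent
\emph{Step 1. On average, at least $cN$ strands of a tube join its short sides.}

Call a segment \emph{thin} if it stays in an open vertical strip of width $2u$ centered on $u\Z$ and has vertical extent at least $r/16$. A thin segment starting in $\Lambda_{3r}$ traverses one of boundedly many tubes. It therefore suffices to find, on average, $cN$ disjoint thin segments starting there.

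By the definition of $N$ and rotational symmetry, $\Lambda_{2r}$ contains on average at least $N/2$ disjoint segments whose terminals differ in height by at least $r/2$. For such a segment $\gamma$, let $\tau_1<\dots<\tau_m$ be the times at which it visits a line $x\in u\Z$ different from the last such line visited. By \eqref{eq:regular} there is a constant $M$ such that, on average, at least $N/4$ of these segments have $m\le M$.

The parts of $\gamma$ before $\tau_2$ and after $\tau_m$ each stay in a strip of width $2u$. If neither is thin, the heights at $\tau_k$ and $\tau_{k+1}$ differ by at least $r/(4M)$ for some $2\le k<m$. Let $\sigma$ be the last time before $\tau_k$ at which $\gamma$ is on the line visited at $\tau_{k-1}$. Then $\gamma[\sigma,\tau_k]$ is a strand of a strip of width $u$, and $\gamma[\sigma,\tau_{k+1}]$ is a strand of a strip of width $2u$. The terminals of one of them differ in height by at least $r/(8M)$.

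Thus either Step 1 is proved, or there is a vertical strip of width at most $2u$ with two boundary intervals $I,J$ that are joined by $cN$ strands on average. These intervals have length $h=\lfloor r/(80M)\rfloor$, and $J$ lies at least $5h$ above $I$.

Let $I_1,\dots,I_4$ be disjoint boundary intervals of this strip in cyclic order, and let $n_{kl}$ count the strands from $I_k$ to $I_l$. Switching gives
\[
\kappa\,\E[n_{13}n_{24}]\le\E[n_{14}n_{23}].
\]
In the applications below the four means are at most $CN$ by \eqref{eq:regular}, so the covariances are $O(N)$ by Lemma~\ref{lem:conc}. Hence $\E n_{13},\E n_{24}\ge cN$ implies $\E n_{14}\ge c'N$.

If $I$ and $J$ are on opposite sides, apply this to $I,I',J,J'$, where primes denote reflection in the axis of the strip. We may therefore assume that they are on the same side. Now apply it to $I,I+2h,J,J+2h$, with vertical translations. This replaces $J$ by $J+2h$. After boundedly many repetitions the strands from $I$ to $J$ are thin.

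\medskip\noindent
\emph{Step 2. Following a route.}

Approximate $r\Gamma$ within $Cu$ by a nearest-neighbor path $z_0,\dots,z_m$ in $10u\Z^2$ that turns through a right angle at every step. Let $Q_k=z_k+\Lambda_{2u}$. Let $T_k$ be the tube whose axis passes through $z_{k-1}$ and $z_k$ and which traverses both $Q_{k-1}$ and $Q_k$.

A segment \emph{follows the route up to $k$} if it is a concatenation of $k$ pieces, the $i$-th lying in $Q_{i-1}\cup T_i\cup Q_i$, and it ends with a strand of $Q_k$ that traverses $Q_k$ inside $T_k$. We show by induction that on average there are $c_kN$ disjoint such segments. Step 1 is the case $k=1$.

Call a strand of $Q=Q_k$ \emph{long} if it joins the middle halves of two different sides, and let $W$ count the long strands. We have $\E W\le CN$.

Let $\mathcal X$ be a largest family of disjoint segments that follow the route up to $k$ and contain at most $M$ long strands each. Let $\mathcal Y$ be the family of strands of $T_{k+1}$ that join its short sides and contain at most $M$ long strands. If the constant $M$ is large, both families have mean size at least $cN$. Both have size at most $W$, and $|\mathcal Y|$ is concentrated. Thus $\E[|\mathcal X||\mathcal Y|]\ge cN^2$.

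For $X\in\mathcal X$ and $Y\in\mathcal Y$, let $\alpha$ be the last strand of $Q$ in $X$ and $\beta$ the first one in $Y$. These two strands are linked. Discard the pairs with $\alpha\subset Y$ or $\beta\subset X$; there are at most $2MW$ of them. For the other pairs, $X\setminus\alpha$ and $Y\setminus\beta$ are unaffected by rearranging $\alpha\cup\beta$.

Switch $\alpha$ and $\beta$ so as to join these two remainders. Both new strands are long, and we obtain $cN^2\le\E[WW']$. Here $W'\le W$ counts the long strands that lie in a segment which follows the route up to $k+1$ and contains at most $2M$ long strands. Since $W\le CN$ overwhelmingly, $\E W'\ge cN$.

Choose one such segment for each strand counted by $W'$. If two of them overlap, their marked strands are at most $4M$ places apart in the sequence of long strands along a trajectory. We can therefore select $W'/(8M+1)$ disjoint ones. This completes the induction, and the proposition follows by taking $\eta$ small.
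\end{proof}

A crossing of an annulus \emph{winds} if its edges contain a circuit surrounding the hole. It is then linked with every other crossing of that annulus.

\begin{corollary}\label{cor:guides}
Each of the following families has size between $cN$ and $CN$, both on average and overwhelmingly:
\begin{enumerate}[(a)]
\item the crossings of $A(r,2r)$ whose first crossings of $A(r,\frac54r)$, $A(\frac54r,\frac32r)$ and $A(\frac32r,2r)$ all wind;
\item the strands of $A(\frac12r,4r)$ that have both terminals on the outer boundary and contain exactly two crossings of $A(r,2r)$, both of which wind;
\item the strands of $A(r,4r)$ that have both terminals on the inner boundary and contain exactly two crossings of $A(r,2r)$, both of which wind;
\item the crossings of $A(r,2r)$, and the crossings of $A(r,4r)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take a curve with the required passages through the annuli. Let each passage make a turn around the hole, closed by a transversal self-intersection. Any sufficiently close segment contains a strand of the required kind. Now apply Proposition~\ref{prop:rsw}, \eqref{eq:regular} and Lemma~\ref{lem:conc}.
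\end{proof}

Let $\mathcal G_j$ be the overwhelming event that there are at least $cN$ strands of type (a) and that $n(r,2r)\le CN$.

\section{Exchanging rays, slow variation, and closing}\label{sec:exchange}

\subsection{The endpoints of rays can be exchanged}

Let $\rho<R$ be powers of $2$. Let $\mathcal J$ be a set of regular scales $i$ with $\rho\le2^i<R$ and $N_i$ large. Suppose that we are given a set of \emph{absorbing points} on edges outside $\Lambda_R$, determined by the states outside $\Lambda_R$ and by independent auxiliary randomness.

A boundary edge $a$ of $\Lambda_\rho$ is a \emph{leg} if the ray leaving $\Lambda_\rho$ through $a$ reaches an absorbing point before it re-enters $\Lambda_\rho$. Let $y_a$ be the first absorbing point it reaches, and put $y=(y_a)_a$. Let $\mathcal D$ be the $\sigma$-algebra generated by:
\begin{itemize}
\item the states off $A(\rho,R)$ and the auxiliary randomness;
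\item the set of legs;
\item the pairing of the other boundary edges of $\Lambda_\rho$ by the rays outside $\Lambda_\rho$.
\end{itemize}

\begin{lemma}[Exchange]\label{lem:exchange}
There are $c_0=c_0(p)\in(0,1)$ and an event $\mathcal B$ with $\P(\mathcal B)\le2\sum_{i\in\mathcal J}\P(\mathcal G_i^c)$ such that the following holds. Let $a,a'$ be boundary edges of $\Lambda_\rho$. Let $g$ be a $\mathcal D$-measurable function of $y$ that vanishes unless $a,a'$ are legs. Put $\Delta=g(y)-g(y')$, where $y'$ is $y$ with $y_a$ and $y_{a'}$ exchanged. If $\Delta$ is integrable, then
\begin{equation}\label{eq:exchange}
|\E\Delta|\le\E\big[\big((1-c_0)^{|\mathcal J|}+\one_{\mathcal B}\big)|\Delta|\big].
\end{equation}
The same holds when $\P$ is conditioned on the presence of a given segment $\sigma\subset\{x<0\}$ from $\Lambda_\rho$ to an absorbing point, provided that $\sigma$ uses neither $a$ nor $a'$.
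\end{lemma}

\begin{proof}
Conditioning on $\sigma$ fixes some states and leaves the others independent. All crossings modified below are disjoint from $\sigma$; in particular, a winding crossing cannot be part of $\sigma$. So one proof covers both cases.

For $i\in\mathcal J$, let $\mu_i$ be the pairing of the boundary edges of $A(2^i,2^{i+1})$ by its strands. Fix a value $\mu$ of $\mu_i$ and two of its crossings $\alpha,\beta$ not in $\sigma$. Let $\mu'$ be $\mu$ with the outer terminals of $\alpha$ and $\beta$ exchanged. We claim that
\begin{equation}\label{eq:flex}
\P(\mu_i=\mu,\ \mathcal G_i)\le C\,\P(\mu_i=\mu').
\end{equation}

Choose a crossing $\gamma\ne\alpha,\beta$ of type (a). Write $\alpha_k,\beta_k,\gamma_k$ for the first crossings of the $k$-th sub-annulus in (a). Switch $\alpha_1$ with $\gamma_1$, then $\beta_2$ with $\gamma_2$, then $\alpha_3$ with $\gamma_3$, each time exchanging outer terminals. Afterwards:
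\begin{itemize}
\item the ray that starts along $\alpha$ follows $\gamma$ and then $\beta$;
\item the ray that starts along $\beta$ follows $\gamma$ and then $\alpha$;
\item the ray that starts along $\gamma$ follows $\alpha$ and then $\gamma$.
\end{itemize}
The new pairing is therefore $\mu'$. The six new pieces are first crossings on these three rays, so they can be recovered from the inner terminal of $\gamma$. On $\mathcal G_i$ there are at least $cN_i-2$ choices of $\gamma$, and $\mu$ has at most $CN_i$ crossings. This proves \eqref{eq:flex}.

Put $c_0=1/(2C)$. Call $\mu$ \emph{flexible} if $\P(\mu_i=\mu')\ge c_0\P(\mu_i=\mu)$ for all such $\alpha,\beta$. If $\mu$ is not flexible, then \eqref{eq:flex} gives $\P(\mathcal G_i\mid\mu_i=\mu)\le\frac12$. Hence the event $\mathcal B$ that some $\mu_i$ is not flexible satisfies the stated bound.

Condition on everything outside these annuli, so that the $\mu_i$ are independent. When $a\ne a'$ are legs, let $\mu_i'$ be obtained by exchanging the outer terminals of the first crossings of the $i$-th annulus on their two rays. This exchanges the tails of the two rays. It preserves the data in $\mathcal D$ and, in each annulus, the unordered pair of inner terminals of the first crossings. These moves are therefore commuting involutions, and each of them changes the sign of $\Delta$.

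Perform them independently with probabilities
\[
t_i=\tfrac12\min\big(1,\P(\mu_i')/\P(\mu_i)\big).
\]
By detailed balance the law is preserved, so $\E\Delta=\E[\Delta\prod_i(1-2t_i)]$. The product lies in $[0,1]$, and off $\mathcal B$ it is at most $(1-c_0)^{|\mathcal J|}$.
\end{proof}

\subsection{Crossing numbers vary slowly}

From here to the end of Section~\ref{sec:pins} we assume that $N_j\to\infty$.

\begin{lemma}\label{lem:vary}
All large $j$ are regular, and $|N_{j+1}/N_j-1|\le CN_j^{-c}$. In particular, for fixed $B$ and large $j$,
\begin{equation}\label{eq:vary}
\tfrac12N_j\le N_i\le2N_j\qquad\text{whenever }j\le i\le j+B\log N_j.
\end{equation}
\end{lemma}

\begin{proof}
Let $N=N_j$ be large and let $\ell\ge2$ satisfy $4^\ell\le N$. Let $\mathcal J$ be the set of regular scales in $[j-\ell,j-2]$; these have $N_i\ge\sqrt N$. We first prove
\begin{equation}\label{eq:ruin}
|N_{j+1}/N_j-1|\le2(1-c_0)^{|\mathcal J|}+CN^{-1/4}.
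\end{equation}

Put $w=2^j$, $\rho=2^{j-\ell}$ and $R=w/2$, and absorb rays when they leave $\{|x|<w\}$. Let $T$ be the set of crossings of $\{-w<x<0\}$ whose right terminal has height in $[-\rho,\rho]$. Continue each $\sigma\in T$ beyond this terminal until it is absorbed. Set $s_\sigma=1$ if this happens on the right and $s_\sigma=-1$ otherwise. Vertical translation invariance gives
\[
\E|T|=(2\rho+1)t(w)\ge\sqrt N,\qquad
\E\sum_{\sigma\in T}s_\sigma=(2\rho+1)\big(2t(2w)-t(w)\big)=\Big(\frac{N_{j+1}}{N_j}-1\Big)\E|T|.
\]

Let $n$ be the number of legs, and let $S$ be the number absorbed on the right minus the number absorbed on the left. Each $\sigma\in T$ contains its own leg, which is absorbed on the left. The continuation of $\sigma$ is absorbed through a different, $\mathcal D$-measurable leg.

Condition on $\sigma$, and apply Lemma~\ref{lem:exchange} to exchange the latter leg with a uniformly chosen one among the $n-1$ legs not on $\sigma$. Summing over $\sigma$ gives
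\[
\Big|\E\sum_{\sigma\in T}s_\sigma\Big|\le\E\Big[|T|\,\frac{|S+1|}{n-1};\ T\ne\emptyset\Big]+2(1-c_0)^{|\mathcal J|}\,\E|T|+4\sum_{i\in\mathcal J}\E\big[|T|;\mathcal G_i^c\big].
\]

By reflection $\E S=0$. Also $\E n\ge\E|T|\ge\sqrt N$, and the fraction is at most $1$. By Lemma~\ref{lem:conc} its $L^2$ norm is at most $CN^{-1/4}$, and the $L^2$ norm of $|T|$ is at most $C\,\E|T|$. The Cauchy--Schwarz inequality now gives \eqref{eq:ruin}.

The running maximum of $2^jN_j$ increases only at regular scales, by a factor at most $4$, and it eventually exceeds $2^j$. Hence the regular scales have lower density at least $\frac12$.

Fix a large $\ell$. There are arbitrarily large regular $j$ such that $[j-\ell,j]$ contains at least $\ell/3$ regular scales. For such a $j$, \eqref{eq:ruin} gives $N_{j+1}\ge N_j/2$, so $j+1$ is regular and has the same property. By induction all large scales are regular. Now take $\ell=\lfloor\log_4N\rfloor\le j/2$ in \eqref{eq:ruin}.
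\end{proof}

\subsection{Many rays leave a small box}

\begin{lemma}\label{lem:series}
For fixed $B$, large $j$ and $2\le\ell\le B\log N_j$, we have $\E\,n(2^j,2^{j+\ell})\ge cN_j/\ell$.
\end{lemma}

\begin{proof}
Put $\rho=2^j$, $r=2^{j+\ell-1}$ and $\nu_\ell=\E\,n(\rho,2r)$. By Corollary~\ref{cor:guides}, $\nu_2\ge cN$. Let $m$ count the oriented strands of $A(\rho,4r)$ that have both terminals on the inner boundary and leave $\Lambda_{2r}$. Then $\E m=\nu_\ell-\nu_{\ell+1}$. Let $L$ count the strands of type (b) at radius $r$, each given an orientation.

Switch the first crossing of $A(r,2r)$ on a strand counted by $m$ with the second crossing on a strand counted by $L$, exchanging outer terminals. This creates two crossings of $A(\rho,4r)$. One new piece is the only crossing of $A(r,2r)$ on the first of them. The other new piece is the second crossing of $A(r,2r)$ on the second of them, counted from its outer end. Hence
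\[
\kappa\,\E[mL]\le\E[n(\rho,4r)^2].
\]

By \eqref{eq:vary}, $\E L$ is of order $N$. Lemma~\ref{lem:conc} therefore gives
\[
cN\,\E m\le C(1+\nu_{\ell+1}^2)+C\sqrt{(1+\E m)N},
\]
so $\nu_\ell-\nu_{\ell+1}\le C(1+\nu_{\ell+1}^2/N)$. As long as $\nu_\ell\ge2\sqrt N$, this implies $\nu_{\ell+1}\ge\sqrt N$ and $1/\nu_{\ell+1}\le1/\nu_\ell+C/N$. The lemma follows by induction.
\end{proof}

\subsection{Closing the trajectory: proof of Proposition~\ref{prop:close}}

Let $r=2^j$ be large. Let $\mathcal L_j$ be the event that $e_0$ lies on a loop contained in $\Lambda_{4r}$ but not in $\Lambda_{2r}$. Let $L$ count the strands of type (c).

If the trajectory of $e_0$ is infinite, the two rays from $e_0$ have distinct first crossings $\alpha,\alpha'$ of $A(r,2r)$. All but at most two strands of type (c) contain neither of them. Let $\beta,\beta'$ be the two crossings in such a strand. Their outer terminals are joined by a segment in $A(r,4r)$ that contains no crossing.

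Switch $\alpha$ with $\beta$ and $\alpha'$ with $\beta'$, exchanging outer terminals. Then $\mathcal L_j$ occurs. Two of the four new pieces are the first crossings of the rays from $e_0$, and there are at most $n(r,2r)^2$ choices for the other two. Therefore
\[
\kappa^2\,\E[L-2;\ e_0\text{ is on an infinite trajectory}]\le\E[n(r,2r)^2;\ \mathcal L_j].
\]
By Corollary~\ref{cor:guides}, $\P(\mathcal L_j)\ge c\theta/N_j$ for all large $j$. The events $\mathcal L_j$ are disjoint, so the proposition follows.\qed

\section{The energy of pins}\label{sec:pins}

\subsection{Marks, pins and energy}

Let $\rho=2^j$ be large. A \emph{mark of scale $j$} is a pair $(z,e)$, where $z\in\rho\Z^2$ and $e$ is the inner boundary edge of a crossing of $z+A(\rho,2\rho)$. The mean number of marks per unit area is at most $CN_j\rho^{-2}$, and every segment of diameter $8\rho$ contains a mark.

To place \emph{pins of scale $j$ at rate $s$}, put an independent Poisson process of intensity $s$ on the edge of each mark. Given $\omega$, the distance travelled by any ray before it meets a pin has $L^q$ norm at most $C_q\rho/s$ for $s\le1$.

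For a point $x$ on a trajectory, let $Y_1(x),Y_2(x)$ be the displacements from $x$ to the next pin in each direction along the trajectory. Set both equal to $0$ if the trajectory has no pin. The \emph{energy} is the expected sum, per unit area, of $\frac12(|Y_1|^2+|Y_2|^2)$ over the pins. Equivalently, we sum the squared Euclidean lengths of the gaps between consecutive pins. Inserting a pin at $x$ changes this sum by
\begin{equation}\label{eq:insert}
|Y_1|^2+|Y_2|^2-|Y_1-Y_2|^2=2\,Y_1\cdot Y_2.
\end{equation}

Fix $b_0\ge1$ with $(1-c_0)^{b_0}\le\frac12$, and put
\[
b=2b_0+4,\qquad\ell_j=\lceil b\log_2N_j\rceil,\qquad s_j=2^{-\ell_j}.
\]
Let $K_j$ be the energy of the pins of scale $j$ at rate $s_j$.

\begin{lemma}\label{lem:lower}
For large $j$ we have $K_j\ge N_j^{1/3}$.
\end{lemma}

\begin{proof}
Let $R$ be a power of $2$ of order $\rho N^{b+1}$. By Lemma~\ref{lem:series}, the annulus $A(\rho,R)$ has on average at least $cN/\log N$ crossings. Each starts at a mark $(0,e)$, and each carries a pin beyond $e$ except with conditional probability $e^{-cN}$. Different crossings carry different pins.

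Put $D=\rho N^{b/2-1/4}$. The mean number of pins within distance $2D$ of the origin is at most $Cs_jN(D/\rho)^2\le C\sqrt N$. So, on average, at least $cN/\log N$ of the marks $(0,e)$ have their next pin at distance at least $D$. Mecke's formula gives
\[
K_j\ge c\,s_j\rho^{-2}D^2\,N/\log N\ge c\sqrt N/\log N.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:step}
For large $j$ and $j'=j+\ell_j$,
\[
K_{j'}\le\Big(1+C\,\frac{\log^2N_j}{N_j}\Big)K_j.
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:slow}, assuming Proposition~\ref{prop:step}]
Take $j_0$ large, and put $j_{k+1}=j_k+\ell_{j_k}$ and $x_k=\log K_{j_k}$. By Lemma~\ref{lem:lower}, $\log N_{j_k}\le3x_k$. Proposition~\ref{prop:step} and \eqref{eq:vary} give
\[
x_{k+1}\le x_k\Big(1+C\,\frac{\log N_{j_k}}{N_{j_k}}\Big)\le x_k\Big(1+C\sum_{j_k\le i<j_{k+1}}\frac1{N_i}\Big).
\]
If $\sum_i1/N_i$ were finite, then $x_k$ would be bounded, and so would $N_{j_k}$. This contradicts $N_j\to\infty$.
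\end{proof}

\subsection{Changing the scale: proof of Proposition~\ref{prop:step}}

Put $\rho'=2^{j'}=\rho/s_j$. By \eqref{eq:vary}, $N_{j'}$ is of order $N$, and both $s_j$ and $s_{j'}$ are of order $N^{-b}$. We first add the pins of scale $j'$ and then remove those of scale $j$.

By \eqref{eq:insert} and Mecke's formula, the derivative of the energy with respect to the rate at either scale is the integral of $2Y_1\cdot Y_2$ over the marks of that scale, in expectation and per unit area. Differentiation is justified because the pins of the other scale give the diameters of the gaps exponential tails.

\medskip\noindent
\emph{Step 1. Adding the new pins.}

Keep the pins of scale $j$ at rate $s_j$, and raise the rate at scale $j'$ from $0$ to $s_{j'}$. The derivative is at most $CN\rho'^{-2}(\rho/s_j)^2=CN$. So the energy increases by at most $CN^{1-b}\le N^{-2}$.

From now on the pins of scale $j'$ have rate $s_{j'}$. Let $K(s)$ be the energy when those of scale $j$ have rate $s\le s_j$. Thus $K(0)=K_{j'}$ and $K(s_j)\le K_j+N^{-2}$. Write
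\[
\langle f\rangle=\rho^{-2}\,\E\sum_{e:\ (z,e)\text{ is a mark of scale }j}\ \int_ef(x)\,dx,
\]
averaged over $z\in\rho\Z^2$ modulo $\rho'\Z^2$. Then
\begin{equation}\label{eq:mecke}
K'(s)=2\langle Y_1\cdot Y_2\rangle,\qquad s\,\langle|Y_1|^2+|Y_2|^2\rangle\le2K(s).
\end{equation}

We will prove that
\begin{equation}\label{eq:ode}
sK'(s)\ge-C\,\frac{\log N}N\,K(s)-CN^{-2}.
\end{equation}
This suffices. Indeed, the pins of scale $j'$ give $|K'(s)|\le CN^{4b+1}$, so $K(0)\le K(N^{-4b-3})+CN^{-2}$. The interval $[N^{-4b-3},s_j]$ has logarithmic length $O(\log N)$. Integrating \eqref{eq:ode} over it and using $K_j\ge1$ proves the proposition.

\medskip\noindent
\emph{Step 2. Ignoring nearby pins.}

All boxes below are centered at $z$. Let $R=2^{k+1}\rho$ with $k=\lceil b_0\log_2N\rceil$. A mark of either scale is \emph{near} if its annulus meets $\Lambda_{2R}$, and \emph{far} otherwise. Pins inherit this terminology.

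Define $Z_1,Z_2$ like $Y_1,Y_2$, but using only the far pins. Given $\omega$, their $L^q$ norms are at most $C_q\rho N^{2b}$. Hence the complement of an overwhelming event contributes at most $N^{-2}$ to averages of $|Z_i|^2$. Put
\[
V=\langle|Z_1|^2+|Z_2|^2\rangle,\qquad U_i=|Y_i|\,\one\{\text{the next pin in direction }i\text{ is near}\}.
\]
We have $Y_i=Z_i$ if there is no near pin, and $|Y_i|\le|Z_i|+U_i$ in all cases.

Overwhelmingly there are at most $N^{2b_0+2}$ near marks. When this holds, the conditional probability of a near pin, given $\omega$ and the far pins, is at most $CN^{-2}$. Consequently
\[
\big\langle(|Z_1|^2+|Z_2|^2)\,\one\{\text{there is a near pin}\}\big\rangle\le CN^{-2}(V+1).
\]

By Mecke's formula, $s\langle U_1^2+U_2^2\rangle$ is the sum per unit area of the squared gaps from pins of scale $j$ to their near neighbors. Such a gap has length at most $CR$ if the neighbor has scale $j$, and at most $C\rho'$ if it has scale $j'$. Every pin borders two gaps, so
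\[
s\langle U_1^2+U_2^2\rangle\le Cs_jN(R/\rho)^2+Cs_{j'}N\le CN^{-2}.
\]
Together with \eqref{eq:mecke}, these estimates give
\begin{equation}\label{eq:reduce}
sV\le4K(s)+CN^{-2},\qquad sK'(s)\ge2s\langle Z_1\cdot Z_2\rangle-CN^{-2}(sV+1).
\end{equation}

\medskip\noindent
\emph{Step 3. Exchanging the legs.}

Apply Lemma~\ref{lem:exchange} in $A(2\rho,R)$, with the far pins as absorbing points. All $k$ scales are regular, $(1-c_0)^k\le1/N$, and $\mathcal B^c$ is overwhelming.

The number $n$ of legs is overwhelmingly at least $cN/\log N$. To see this, take $R'$ to be a power of $2$ of order $\rho N^{2b+1}$. By Lemmas~\ref{lem:series} and~\ref{lem:conc}, the annulus $A(2\rho,R')$ overwhelmingly has that many crossings. Each of them carries a far pin except with conditional probability $e^{-cN}$.

Fix $e$ and $x\in e$. The event that $(z,e)$ is a mark and that its trajectory carries a far pin belongs to $\mathcal D$. Only this event contributes to the averages of the $Z_i$, and we work on it. Measure the positions $y_a$ from $x$. Then $Z_1=y_{a_1}$ and $Z_2=y_{a_2}$ for two distinct $\mathcal D$-measurable legs. Put
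\[
\Sigma=\sum_ay_a,\qquad\Xi=\frac1n\sum_a|y_a|^2,
\]
with $\Xi=0$ off this event. Every leg starts a crossing of $A(2\rho,4\rho)$, so $\|\Xi\|_q\le C_q\rho^2N^{4b+1}$. Complements of overwhelming events are therefore negligible for $\Xi$ as well.

Exchange $a_2$ with a uniformly chosen leg other than $a_1$. This replaces $Z_1\cdot Z_2$ by $y_{a_1}\cdot(\Sigma-y_{a_1})/(n-1)$. Next exchange $a_1$ with a uniformly chosen leg. This replaces the last expression by
\[
\frac{|\Sigma|^2-n\Xi}{n(n-1)}\ \ge\ -\frac{\Xi}{n-1}.
\]
The second exchange also replaces $|Z_1|^2$ by $\Xi$.

In each of these three applications of \eqref{eq:exchange}, the average of $|\Delta|$ over the chosen leg is at most $C(|Z_1|^2+|Z_2|^2+\Xi)$. So each error is at most $CN^{-1}(V+\langle\Xi\rangle)+N^{-2}$. The third application gives $\langle\Xi\rangle\le CV+CN^{-2}$. The first two then give
\[
\langle Z_1\cdot Z_2\rangle\ge-C\,\frac{\log N}N\,V-CN^{-2}.
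\]
Combined with \eqref{eq:reduce}, this is \eqref{eq:ode}.\qed

\section{Completion of the proof: bounded crossing numbers}\label{sec:bounded}

Assume that $\liminf_jN_j<\infty$ and $\theta>0$. Let $\eps(s)$ be the probability that $e_0$ lies on a finite loop of diameter at least $s$. Note that $\eps(s)\to0$ as $s\to\infty$.

\subsection{There is one infinite trajectory}

\begin{lemma}\label{lem:unique}
Almost surely there is exactly one infinite trajectory.
\end{lemma}

\begin{proof}
At most $n(r,2r)$ infinite trajectories meet $\Lambda_r$. By \eqref{eq:upper}, Fatou's lemma and ergodicity, their total number is a constant $k$ with $1\le k<\infty$.

Suppose that a given vertex is shared by two distinct infinite trajectories with probability $\delta>0$. Take $m=\lceil2k^2/\delta\rceil$ vertices at mutual distance at least $s$. With probability at least $\delta/2$, at least $k^2$ of them are shared. Then two of them are shared by the same pair of trajectories. Changing the states of these two vertices joins the two segments between them into a loop. Hence $\delta\le Cm^2\eps(s)$, which is false for large $s$. So distinct infinite trajectories almost surely never meet.

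If $k\ge2$, take a box that meets two of them. Choose its states so as to maximize the number of edges incident to the box that lie on infinite trajectories. A loop that meets an infinite trajectory inside the box could be merged into it, so all these edges lie on infinite trajectories. At least two such trajectories still meet the box, and by connectedness two of them share a vertex. Only finitely many states were changed, so this event has positive probability, a contradiction.
\end{proof}

\subsection{Arcs cross evenly}

We use the intersection number $I(\alpha,\beta)\in\Z/2\Z$ of two curves on the sphere, defined when the endpoints of each avoid the other. It is additive in each curve and vanishes for two closed curves.

Let $\mathcal X$ be a set of $M$ edge midpoints at mutual distance at least $s$. An \emph{$\mathcal X$-arc} is a portion of the infinite trajectory between two points of $\mathcal X$, or from such a point to infinity. Let $\mathrm{Odd}$ be the event that $I(\alpha,\beta)=1$ for two disjoint $\mathcal X$-arcs that have no common endpoint and are not both unbounded.

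\begin{lemma}\label{lem:even}
We have $\P(\mathrm{Odd})\le CM^4\eps(s)$.
\end{lemma}

\begin{proof}
Two segments with $I(\alpha,\beta)=1$ are linked. Otherwise there would be paths $\alpha_0\subset\alpha$ and $\beta_0\subset\beta$ with the same terminals, such that $\alpha_0$ avoids $\beta$ and $\beta_0$ avoids $\alpha$. Since $\alpha+\alpha_0$ and $\beta+\beta_0$ are closed, we would have
\[
I(\alpha,\beta)=I(\alpha+\alpha_0,\beta)=I(\alpha+\alpha_0,\beta_0)=0.
\]

It suffices to bound, uniformly in large $R$, the probability of an odd pair whose bounded arcs lie in $\Lambda_R$. Cut an unbounded arc at its last exit from $\Lambda_R$. Apply Lemma~\ref{lem:switch} so as to close up the portion of the trajectory between the two arcs. This produces a loop through two points of $\mathcal X$.

In the new configuration, each of the four terminals is either a point of $\mathcal X$ or one of the two edges through which a ray leaves $\Lambda_R$ forever. Summing over the terminals gives the bound.
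\end{proof}

\subsection{Rearranging two arcs changes the connections}

Cut the trajectories at the midpoints of four edges in $\Lambda_R$. Fix the states outside $\Lambda_R$, and possibly some states inside, leaving the others independent. There are ten \emph{terminals}: the eight sides of the cuts, and the two ends of the infinite trajectory, which do not depend on the states in $\Lambda_R$. Five \emph{arcs} join the terminals in pairs.

For a set $\tau$ of four terminals define $\omega^\tau$ as follows. If $\tau$ consists of the terminals of two arcs, choose a rearrangement of their union, changing only unfixed states, with probability proportional to its weight. Otherwise let $\omega^\tau=\omega$. Then $\omega^\tau$ has the same law as $\omega$.

\begin{lemma}\label{lem:gap}
There is an absolute constant $C$ such that every function $F\in[0,1]$ of the pairing of the terminals satisfies
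\[
\var F\le C\sum_\tau\P\big(F(\omega)\ne F(\omega^\tau)\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Follow the arcs from the terminals in a fixed order, revealing states as they are met. Let $h_v$ be the increment of the Doob martingale of $F$ when $v$ is revealed, and $h_v=0$ if it never is. Then $\var F=\sum_v\E[Fh_v]$.

Condition on all states other than $\omega_v$. Then $h_v$ has mean zero. Moreover, $F$ does not depend on $\omega_v$ unless the four rays from $v$ reach four terminals without returning to $v$. Let $V_\tau$ be the set of vertices for which these terminals form $\tau$, and put $S_\tau=\sum_{v\in V_\tau}h_v$. It follows that $\var F=\sum_\tau\E[FS_\tau]$.

The event $v\in V_\tau$ does not depend on $\omega_v$. On this event, the three states of $v$ give rearrangements of the same union of two arcs. Hence $S_\tau$ has mean zero on every class of rearrangements, and
\[
\E[FS_\tau]=\E\big[(F(\omega)-F(\omega^\tau))\,S_\tau(\omega)\big].
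\]

It remains to show that $\|S_\tau\|_2\le C$. For terminals $a,b$, let $S_{a,b}$ be the sum of those increments that are made while following the arc from $a$, at vertices lying on the arc from $b$. The set $V_\tau$ is either empty or the set of common vertices of two arcs, so $|S_\tau|\le\max_{a,b}|S_{a,b}|$.

The sum of all increments made along the arc from $a$ has $L^2$ norm at most $1$. The sum of those made off the arc from $b$ is a martingale if we reveal the arc from $b$ first and then run the original exploration. It too has norm at most $1$. Subtracting gives $\|S_{a,b}\|_2\le2$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:bounded}}

Let $c_1\in(0,1)$ be an absolute constant so small that the right-hand side in Lemma~\ref{lem:gap} is less than $1/100$ when all its probabilities are at most $c_1$.

\medskip\noindent
\emph{Step 1. Choice of the edges.}

Since $\theta>0$, there is a pattern $\eta$ of states in a finite box around $e_0$, given which the trajectory of $e_0$ is infinite with probability at least $1-c_1/100$. We choose $M$, then $s$, then $L$ sufficiently large.

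Pick a vertex $z$ and a translate $e_1$ of $e_0$ uniformly and independently in $\Lambda_L$. Let $e_2,e_3,e_4$ be the successive rotations of $e_1$ about $z$ by right angles. Pick $M$ further edges independently and uniformly in $\Lambda_{4L}$, and let $\mathcal X$ be the set of all $M+4$ midpoints. Let $\mathcal E$ be the event that the corresponding translate and rotations of $\eta$ occur around $e_1,\dots,e_4$.

Say that $\mathcal X$ \emph{separates} if, along the infinite trajectory, one of the $M$ further points lies between any two of the $e_i$, and on each side of every $e_i$. Among $M+2$ independent uniform points, at most $M+1$ pairs are consecutive on the trajectory and at most two points are extreme. Moreover, the law of each pair $(e_i,e_k)$ is at most a constant times that of two independent uniform edges of $\Lambda_{4L}$. By exchangeability, separation fails with probability at most $C/M$ for large $L$.

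Conditioning on $\mathcal E$ multiplies this bound by a factor depending only on $\eta$. We can therefore fix $z$ and $\mathcal X$, with all mutual distances at least $s$, so that separation fails with probability at most $c_1/100$ under $\P_*=\P(\,\cdot\mid\mathcal E)$.

Call a configuration \emph{typical} if $e_1,\dots,e_4$ lie on the infinite trajectory, $\mathcal X$ separates, and $\mathrm{Odd}$ does not occur. Approximation by cylinder events shows that the three distant patterns change the probability that $e_i$ is on the infinite trajectory by $o(1)$ as $s\to\infty$. Together with Lemma~\ref{lem:even}, this gives
\[
\P_*(\text{typical})\ge1-c_1/10.
\]

\medskip\noindent
\emph{Step 2. Two typical configurations with different orders.}

Up to reversal, there are twelve orders in which the infinite trajectory can visit $e_1,\dots,e_4$. The measure $\P_*$ is invariant under rotation about $z$, and this rotation fixes none of the orders. So each order has probability at most $\frac12$, while one of them has probability at least $\frac1{24}$. Its indicator $F$ has variance at least $\frac1{48}$.

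By Kolmogorov's zero-one law, the mean conditional variance of $F$ given the states outside $\Lambda_R$ exceeds $\frac1{100}$ for large $R$. Lemma~\ref{lem:gap} and Jensen's inequality give a set $\tau$ with $\P_*(F(\omega)\ne F(\omega^\tau))\ge c_1$. Hence, with positive probability, $\omega$ and $\omega^\tau$ are both typical and have different orders. Fix such a pair.

\medskip\noindent
\emph{Step 3. The topological obstruction.}

Identify both ends of the trajectory with the point $\infty$ of the sphere. Write the trajectory in $\omega$ as
\[
\cdots\,c\longrightarrow a\,\cdots\,b\longrightarrow d\,\cdots,
\]
where the arrows are the two rearranged arcs. All four $e_i$ remain on the infinite trajectory in $\omega^\tau$, so the new arcs are $cb$ and $ad$. Since the orders differ, the block from $a$ to $b$ contains two or three of the $e_i$. Thus $a\ne b$, and we may assume $d\ne\infty$. By separation, there is a point $m\in\mathcal X$ strictly between $a$ and $b$, and a point $o\in\mathcal X$ beyond $d$.

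Draw the complete bipartite graph with parts $\{a,b,o\}$ and $\{c,d,m\}$ as follows:
\begin{itemize}
\item $ac$ and $bd$ are the arcs of $\omega$;
\item $ad$ and $bc$ are the arcs of $\omega^\tau$;
\item $am$, $bm$, $od$ and $oc$ are common to both configurations, with $oc$ ending at or passing through $\infty$;
\item $om$ is any curve avoiding the other four vertices.
\end{itemize}

Van Kampen's theorem \cite{vK} states that in any drawing of $K_{3,3}$ on the sphere, the intersection numbers of the pairs of edges with no common endpoint have odd sum.

The edge $om$ is paired with $ac$, $bd$, $ad$ and $bc$. The first two of these cover the same lattice edges as the last two, so the four terms add up to zero. Every other pair consists of two curves from the same configuration, at least one of which is bounded. One of these pairs is therefore odd. Splitting $oc$ at $\infty$ if necessary, we find that $\mathrm{Odd}$ occurs in $\omega$ or in $\omega^\tau$. This contradicts typicality.\qed

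\appendix

\section{A concentration estimate for strands}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:conc}]
Follow the strand from $e$ on its own. Let $h_{e,v}$ be the increment of the Doob martingale of $F_e$ at the first visit to $v$, and $h_{e,v}=0$ if $v$ is not visited. Then
\[
Z-\E Z=\sum_{e,v}h_{e,v}.
\]
Put $Q_e=\sum_vh_{e,v}^2$ and $Q=\sum_eQ_e$.

For an ordered list $I$ of boundary edges, follow their strands in turn. Keep the term $h_{e,v}$ only when no earlier strand of the list has visited $v$. The sum $M_I$ of the terms kept is a martingale whose quadratic variation is at most $Q$. By Burkholder's inequality, $\|M_I\|_q\le C_q\|Q\|_{q/2}^{1/2}$.

Now include each $e$ in $I$ independently with probability $s$, and order $I$ uniformly. A vertex $v$ is visited from $k(v)\le4$ boundary edges, because it lies on at most two strands. Each of these edges is the first to visit $v$ with probability $\phi_{k(v)}(s)$, where
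\[
\phi_k(s)=\frac{1-(1-s)^k}k.
\]
So the average of $M_I$ over $I$ is $\sum_{e,v}\phi_{k(v)}(s)\,h_{e,v}$.

The polynomials $\phi_1,\dots,\phi_4$ are linearly independent. Hence there are $s_1,\dots,s_4\in(0,1)$ and real numbers $\lambda_1,\dots,\lambda_4$ such that $\sum_i\lambda_i\phi_k(s_i)=1$ for $k=1,\dots,4$. It follows that $Z-\E Z$ is a fixed linear combination of averages of the $M_I$, and
\[
\|Z-\E Z\|_q\le C_q\|Q\|_{q/2}^{1/2}.
\]

We finish by induction over $q=2,4,8,\dots$, under the weaker hypothesis that $\sum_e\E|F_e|^k\le C_k(1+m)$ for every integer $k\ge1$. Each $Q_e$ is a function of the strand from $e$, and Burkholder's inequality gives $\E Q_e^k\le C_k\E|F_e|^{2k}$. So the family $(Q_e)$ satisfies the same hypothesis. Therefore $\|Q\|_{q/2}\le C_q(1+m)$, directly for $q=2$ and by the induction hypothesis for larger $q$.
\end{proof}

\section{Summary of notation}

\begin{center}
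\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|l|l}
Notation & Meaning & Reference\\\hline
$N_j$ & Mean number of strip crossings at scale $2^j$ & Section~\ref{sec:tools}\\
$n(r,R)$ & Number of crossings of $A(r,R)$ & Section~\ref{sec:tools}\\
$\kappa$ & Constant in the switching lemma & Lemma~\ref{lem:switch}\\
$\theta$ & Probability that $e_0$ is on an infinite trajectory & Section~\ref{sec:structure}\\
$\mathcal G_j$ & A positive fraction of the crossings have type (a) & Section~\ref{sec:rsw}\\
$y_a$ & Endpoint of the ray from the leg $a$ & Section~\ref{sec:exchange}\\
$K_j$ & Energy of the pins of scale $j$ at rate $s_j$ & Section~\ref{sec:pins}\\
$\eps(s)$ & Probability that $e_0$ is on a loop of diameter $\ge s$ & Section~\ref{sec:bounded}
\end{tabular}
\end{center}

\end{document}
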